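\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,url}

\numberwithin{equation}{section}

\newenvironment{proclaim}[1]
  {\par\medskip\noindent{\bf #1} \it}
  {\rm\par\medskip}

\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Min}{Min}

\theoremstyle{plain}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
  \newtheorem{defn}[thm]{Definition}

\begin{document}

\title[JSJ-decompositions over small groups]
{JSJ-decompositions of finitely presented groups over small groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{JSJ-decomposition, small group, complex of groups, Bass-Serre theory}
\subjclass[2020]{20F65, 20E08, 57M07}

\begin{abstract}
For every finitely presented group we construct a JSJ-decomposition which
describes all of its splittings over small subgroups. Each vertex group is
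rigid, or small, or the fundamental group of a complex of groups over a compact
surface, and in the last case the splittings come from curves on the surface.
This extends the theorem of Fujiwara and Papasoglu from slender groups to small
groups. It answers a question of Rips, and it gives the description of flexible
vertices asked for by Guirardel and Levitt.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Jaco-Shalen \cite{JS} and Johannson \cite{J}, incompressible tori
in a closed orientable irreducible 3-manifold can cross each other essentially
only inside Seifert pieces. JSJ theory looks for the same picture in a group:
two splittings should be incompatible only because they come from intersecting
curves on a surface. This was established for cyclic and two-ended edge groups
by Sela \cite{S}, Rips-Sela \cite{RS} and Bowditch \cite{Bo}.

Recall that a group is \emph{slender} if all its subgroups are finitely
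generated, and \emph{small} if it contains no free group of rank two.
Dunwoody-Sageev \cite{DS} treated slender edge groups under a minimality
assumption. Fujiwara and Papasoglu \cite{FP} removed the assumption. They showed
that every finitely presented group has a decomposition describing all its
slender splittings, with enclosing vertex groups which are extensions of
2-orbifold groups by slender groups.

The class of small groups is much larger, since it contains all solvable and all
amenable groups. Rips asked whether finitely presented groups have a
JSJ-decomposition over small groups \cite[Problem 1.1]{AIM}. It is observed in
\cite{FP} that the enclosing construction given there applies to a single pair
of small splittings. However, the resulting edge groups need not be small
\cite[Section 6]{FP}, and this stops the induction. The problem list \cite{AIM}
records the expectation that enclosing groups are fundamental groups of
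complexes of groups over surfaces, in which one fiber group labels the edges and
faces but the maps between them need not be onto.

Guirardel and Levitt \cite{GL} later defined JSJ-decompositions by a universal
property, and proved that finitely presented groups have them over any class of
subgroups. The content of the theory then lies in the structure of the
\emph{flexible} vertex groups, those which fail to be elliptic in some
splitting. They determine this structure under hypotheses of slenderness or
acylindricity, and in their introduction they pose the case of small groups as
an open problem. Complexes of groups also appear in Dunwoody's work \cite{D2} on
a single action on an $\mathbb R$-tree.

In this paper we solve the problem for all finitely presented groups. A simple
example shows the new feature. The group $BS(1,2)\times\Z$ acts on the product
of a trivalent tree and a line. The quotient is a torus, but the complex itself
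branches and the stabilizers of its squares are not normal. So the surface has
to be found in the quotient.

We need some terminology. Fix a family $\A$ of small subgroups of $G$, closed
under conjugation, under passing to subgroups, and under passing to overgroups
of index two. The main example is the family of all small subgroups; the
amenable, the virtually solvable and the slender subgroups are others. A
\emph{splitting} is a $G$-tree with edge stabilizers in $\A$. A subgroup is
\emph{rigid} if it fixes a point in every splitting. A tree \emph{dominates}
another if it maps to it equivariantly. An \emph{enclosing group} is a subgroup
acting on a contractible 2-complex $X$ whose quotient is a compact surface, with
rigid vertex stabilizers and with edge stabilizers in $\A$. We also require the
stabilizers of faces and edges to be conjugate into one another, up to index two
for edges over the boundary (Definition \ref{defn,enclosing}).

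The paper is organized as follows. Section 2 collects facts on trees. In section
3 we produce a splitting $U$ which is maximal for domination. In section 4 we
compare $U$ with one other splitting, using squares in a product of trees as in
\cite{FP}, \cite{G2} and \cite{GL}. Section 5 contains the main new step,
Proposition \ref{prop,cut}. We never split $G$ along the boundary of a partial
enclosing group. Instead we cut the vertex groups of $U$ along arcs, one at a
time, and show that after each cut every splitting still meets the pieces in
arcs. In section 6 we assemble the surfaces and prove the following.

\begin{proclaim}{Theorem \ref{thm,jsj}.}
Every finitely presented group $G$ has a finite graph of groups decomposition
$\Gamma$ with the following properties.
\begin{enumerate}
\item All edge groups are rigid.
\item Each vertex group is rigid, small, or enclosing. In the last case each
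adjacent edge group fixes a vertex of the complex $X$.
\item Every splitting $T$ is dominated by a refinement of $\Gamma$ whose new
edge groups lie in $\A$. It is obtained by splitting the small vertex groups,
and by cutting each surface along finitely many disjoint simple closed curves
and arcs.
\item If $T$ is given in advance, then $\Gamma$ and the curves for $T$ can be
chosen so that each curve lifts to trees in $X$. The group of the curve is then
an ascending HNN extension of a face group, or an extension of $D_\infty$ by a
face group.
\end{enumerate}
\end{proclaim}

The edge groups of $\Gamma$ need not be small. If one insists on edge groups in
$\A$, as \cite{GL} does, then several surfaces may lie in one vertex group.

\begin{proclaim}{Theorem \ref{thm,flexible}.}
Let $Q$ be a flexible vertex group of a JSJ-decomposition over $\A$ of a
finitely presented group $G$. Then either $Q$ is small, or $Q$ acts cocompactly
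on a contractible 2-complex with rigid vertex stabilizers which is a union of
complexes of enclosing groups, meeting only at vertices. In the second case the
quotient is a compact surface with finitely many points identified, and the
restriction to $Q$ of any splitting is dominated by the tree dual to a finite
system of disjoint simple closed curves and arcs on this surface.
\end{proclaim}

This confirms the picture expected in \cite{AIM}, with one qualification: we
prove that the edge and face groups embed in one another, and not that they are
isomorphic. See section 7.

\section{Small groups acting on trees}

Throughout, $G$ is finitely presented and $\A$ is as above. Trees are
simplicial, and all actions on trees and graphs are without inversions.
Splittings need not be minimal. A splitting has \emph{finite type} if it is
cocompact and its edge stabilizers are finitely generated. Its vertex
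stabilizers are then finitely generated as well, and there are only countably
many such splittings.

A subgroup $L$ is \emph{elliptic} in a tree $T$ if it fixes a point, and
\emph{hyperbolic} if it contains a hyperbolic element. In the second case
$\Min_T(L)$ denotes its minimal subtree. A group generated by finitely many
elements and finitely many elliptic subgroups is elliptic or hyperbolic
\cite[\S I.6.5]{Se}. Rigidity passes to conjugates, to subgroups and to
overgroups of finite index. For $K\le G$, a $K$-tree is \emph{admissible} if its
edge stabilizers lie in $\A$ and all rigid subgroups of $K$ are elliptic in it.

If a vertex stabilizer acts on a tree $R$ in which the incident edge groups are
elliptic, we may \emph{substitute} $R$ for the vertex. In particular, if the
edge stabilizers of $T_1$ are elliptic in $T_2$, then $T_1$ has a refinement
dominating $T_2$, each of whose edge stabilizers fixes an edge of $T_1$ or of
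$T_2$ \cite[Proposition 2.2]{GL}.

We write $A\preceq B$ if a $G$-conjugate of $A$ lies in $B$, and $A\approx B$ if
$A\preceq B\preceq A$. The $\approx$-class of a subgroup is its \emph{type}.

A small group acting on a tree fixes a vertex, fixes an end, or preserves a line
\cite{PV}. Let $L\le G$ be small. We call an $L$-tree $A$ \emph{elementary} if
$L$ is hyperbolic and $A=\Min_A(L)$. This holds, for instance, if $A$ is
cocompact, has an edge and has no terminal vertex.

If $A$ is elementary and is not a line we call it \emph{ascending}. Then $L$
fixes an end, which we put at the top. Change of height gives a homomorphism
$\chi:L\to\Z$ whose kernel is the set of elliptic elements. Let $t$ map to a
generator of $\chi(L)$. The translates of the axis of $t$ by $\ker\chi$ form an
invariant subtree, so they cover $A$. Hence $\ker\chi$ is transitive on the
points of each height, and $A/L$ is the quotient of this axis by
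$\langle t\rangle$. The next lemma follows at once.

\begin{lem}[Elementary trees]\label{lem,elementary}
Let $A$ be an elementary $L$-tree.
\begin{enumerate}
\item The edges at each vertex $a$ fall equivariantly into two \emph{sides}, one
of which is a single edge. The subgroup $L_a^0\le L_a$ preserving each side is
transitive on each side.
\item Every line in $A$ meets every orbit of edges.
\item Any two edge stabilizers are conjugate into each other in $L$. They are
joined by a finite sequence of edge stabilizers in which consecutive terms are
nested.
\end{enumerate}
\end{lem}

\begin{lem}[Comparison]\label{lem,compare}
Let $A,A'$ be admissible elementary $L$-trees, and suppose that the edge
stabilizers of $A$ are rigid. Then $A$ and $A'$ have the same hyperbolic
elements.

Suppose that the edge stabilizers of $A'$ are rigid too. Then the two trees are
both lines, with the same kernel, or both ascending. Their edge stabilizers have
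the same type. There is an equivariant map $\lambda:A\to A'$, sending vertices
to vertices and edges to geodesics, such that $A/L$ traverses each edge of
$A'/L$ exactly once. In the ascending case, a vertex $u$ on the axis of $t$ is
sent to the lowest point fixed by $L_u$ on the axis of $t$ in $A'$.
\end{lem}

\begin{proof}
Elements elliptic in $A$ are rigid, so they are elliptic in $A'$. A subgroup of
finite index in $L$ fixes an end of each tree. It thus has two nonzero
homomorphisms to $\Z$ whose kernels are its two sets of elliptic elements. These
kernels are nested, hence equal.

Now let both trees have rigid stabilizers. If one is a line, the kernel of that
action is rigid and normal, so it acts trivially on the other tree. Then both
are lines with a faithful action of the same group $\Z$ or $D_\infty$, and we
let $\lambda$ be any monotone equivariant map sending vertices to vertices.

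Suppose both are ascending. The group $N$ of elliptic elements is the same for
both, so we can use the same $t$, chosen to translate upwards in $A$. For $u$ on
its axis, $N$ is the increasing union of the groups $t^kL_ut^{-k}$. The group
$L_u$ fixes an upward ray of the axis of $t$ in $A'$. It does not fix the whole
axis, for then $N$ would, and $A'$ would be a line. So $\lambda(u)$ is defined.
The map is monotone and commutes with $t$ on the axis, and it extends
equivariantly. Some edge stabilizer of $A$ then fixes an edge of $A'$. By
symmetry and Lemma \ref{lem,elementary}(3) the types agree.
\end{proof}

We use Dunwoody's tracks \cite{D1} in the following form. The same argument
appears in \cite[Section 5]{FP} and \cite[Section 2]{GL}.

\begin{lem}[Tracks]\label{lem,tracks}
Let a group $K$ act cocompactly on a simply connected 2-complex $M$ made of
triangles, each cell being fixed pointwise by its stabilizer. Let
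$Y_0\leftarrow Y_1\leftarrow\cdots$ be $K$-trees, each a collapse of the next,
with compatible equivariant maps $f_j:M^{(0)}\to Y_j^{(0)}$. Then there are a
cocompact $K$-tree $S$ dominating every $Y_j$, an index $k$, and equivariant
maps $M^{(1)}\to S\to Y_k$ such that the second map sends edges to edges, and
the composition sends each edge $[a,b]$ to the geodesic $[f_k(a),f_k(b)]$. If
$K$ acts freely on $M$, the edge stabilizers of $S$ are finitely generated.
\end{lem}

\begin{proof}
Extend $f_j$ by sending edges to geodesics and triangles to tripods. The
preimage $P_j$ of the midpoints of edges is an invariant union of disjoint
two-sided tracks, and we can arrange that $P_j\subset P_{j+1}$. The tree dual to
$P_j$ maps to $Y_j$. By \cite{D1} there is a bound on the number of disjoint,
pairwise non-parallel tracks in the finite complex $M/K$. So for some $k$, each
track of each $P_j$ is parallel to a track of $P_k$. Let $S$ be dual to $P_k$.
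If the action is free, the stabilizer of a track acts freely and cocompactly on
a connected graph.
\end{proof}

Taking for $M$ a triangulated Cayley complex and a constant sequence of trees,
we see that every splitting is dominated by one of finite type.

\section{Maximal splittings}

\begin{defn}[Maximal splitting]
A splitting $U$ is \emph{maximal} if it dominates every splitting which
dominates it. It is \emph{reduced} if, whenever $G_e=G_v$ for an endpoint $v$ of
an edge $e$, the two endpoints of $e$ lie in the same orbit.
\end{defn}

The first lemma is a variant of \cite[Proposition 3.5]{FP}.

\begin{lem}\label{lem,rank}
Let $E_0$ be small and finitely generated. There is a bound on the length of
chains $E_0\ge E_1\ge\dots\ge E_n$ such that, for each $i<n$, there is an
$E_0$-tree $R_i$ in which $E_i$ is hyperbolic and $E_{i+1}$ is elliptic.
\end{lem}

\begin{proof}
Let $E'$ be the intersection of the subgroups of index at most two in $E_0$. It
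is finitely generated and fixes an end of each $R_i$, which gives homomorphisms
$\chi_i:E'\to\Z$. If $g_i\in E_i$ is hyperbolic in $R_i$, then
$\chi_i(g_i^2)\ne0$ and $\chi_i(g_j^2)=0$ for $j>i$. So the $\chi_i$ are
linearly independent.
\end{proof}

\begin{prop}[Existence of maximal splittings]\label{prop,maximal}
Every splitting is dominated by a reduced maximal splitting of finite type.
\end{prop}

\begin{proof}
Collapsing an orbit of edges which violates reducedness does not change the
elliptic subgroups. By countability and Zorn's lemma, it therefore suffices to
find a splitting of finite type dominating all terms of a sequence
$U_1,U_2,\dots$ of splittings of finite type, each dominating the previous one.
Call a subgroup \emph{stable} if it is elliptic in all $U_j$.

We claim that each $U_k$ is dominated by a collapse $U_k'$ of some $U_j$ having
stable edge stabilizers. Put $V_0=U_k$. Given a collapse $V_i$ of one of the
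trees, choose $j$ so large that $U_j$ dominates $V_i$ and every unstable edge
stabilizer of $V_i$ is hyperbolic in $U_j$. Map $U_j$ to $V_i$ equivariantly,
sending edges to geodesics, and form $V_{i+1}$ by collapsing the edges which go
to points. Then $V_{i+1}$ dominates $V_i$. Each of its edge stabilizers lies in
an edge stabilizer of $V_i$ and is elliptic in $U_j$. So an unstable edge
stabilizer of $V_n$ is the last term of a chain as in Lemma \ref{lem,rank},
starting with an edge stabilizer of $U_k$. For large $n$ there is none, which
proves the claim.

Stable subgroups are elliptic in every $U_k'$. Hence there are splittings $Y_k$
with stable edge stabilizers, each refining the previous one, such that $Y_k$
dominates $U_k'$. Apply Lemma \ref{lem,tracks} to the Cayley complex.
\end{proof}

From now on $U$ is a fixed reduced maximal splitting of finite type. If $e$ is
an edge of $U$ and $G_e$ acts on a tree $R$, we put $R_e=\Min_R(G_e)$ when $G_e$
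is hyperbolic, and $R_e=\emptyset$ when it is elliptic.

\begin{lem}[Vertex groups of $U$]\label{lem,vertex}
Let $v$ be a vertex of $U$ and let $R$ be a $G_v$-tree with edge stabilizers in
$\A$.
\begin{enumerate}
\item If $R_e=\emptyset$ for all edges $e$ at $v$, then $G_v$ is elliptic in
$R$.
\item Let $P\in\A$ be a subgroup of $G_v$ which is hyperbolic in $R$, and put
$R_0=\Min_R(P)$. Suppose that $gR_0$ shares no edge with $R_0$ for
$g\in G_v\setminus P$, and that $G_e\le P$ for each edge $e$ at $v$ such that
$R_e$ shares an edge with $R_0$. Then $G_v=P$.
\item If some edge $r$ of $R$ lies in $R_e$ for exactly one edge $e$ at $v$,
then $G_e$ contains a $G$-conjugate of itself which is elliptic in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Substitute $R$ for $v$ and use maximality.

(2) Let $\bar R$ be obtained by collapsing the edges outside $G_vR_0$. The
images of the translates of $R_0$ cover $\bar R$, and two of them share at most
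a vertex. So the incidence graph between $G_v/P$ and the vertices of $\bar R$ is
a tree (the skeleton of \cite{G1}). Its edge stabilizers lie in conjugates of
$P$. Each incident edge group lies in a conjugate of $P$ or is elliptic in
$\bar R$. By (1), $G_v$ fixes a vertex of the skeleton. It fixes no vertex of
$\bar R$, so $G_v=P$.

(3) Collapse the edges outside $G_vr$ and apply (2) with $P=G_e$. We get
$G_v=G_e$. Since $U$ is reduced, there is an edge $e'\ne e$ at $v$ in the
$G$-orbit of $e$, and $G_{e'}\le G_e$. If $G_{e'}$ were hyperbolic in $R$, then
$R_{e'}$ would contain a line of $R_e$. By Lemma \ref{lem,elementary}(2), $r$
would lie in $R_{ge'}$ for some $g\in G_e$, although $ge'\ne e$.
\end{proof}

\section{Pairs of splittings}

Let $T$ be any splitting. A \emph{square} is a pair $(e,z)$, where $e$ is an
edge of $U$ and $z$ is an edge of $T_e$. These are the squares of the core
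complex of \cite[Section 4]{FP}. There are finitely many $G$-orbits of squares,
and the stabilizer of $(e,z)$ is $G_e\cap G_z$. A \emph{trace} of $z$ is a
component of the union of the edges $e$ for which $(e,z)$ is a square.

\begin{lem}[Traces]\label{lem,trace}
Each trace of $z$ is an elementary tree for its stabilizer in $G_z$. Its edge
stabilizers are the stabilizers of the corresponding squares.
\end{lem}

\begin{proof}
The stabilizer is small and acts cocompactly. There is no terminal vertex by
Lemma \ref{lem,vertex}(3), because a $G$-conjugate of a group hyperbolic in $T$
is hyperbolic in $T$.
\end{proof}

A \emph{block} is a component of the union of the edges of $U$ whose stabilizers
are not rigid. A block is \emph{hanging} if, for every splitting $T$, all
squares $(e,z)$ with $e$ in the block have rigid stabilizers.

\begin{prop}[Rigid fiber]\label{prop,fiber}
The stabilizer of a block which is not hanging is small.
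\end{prop}

\begin{proof}
Choose $T$ and a square over the block whose stabilizer is not elliptic in some
splitting $R$. Consider the equivalence relation on squares generated by
$(e,z)\sim(e,z')$, and by $(e,z)\sim(e',z)$ for $e,e'$ in one trace of $z$. Let
$\mathcal C$ be the class of our square and let $S$ be its stabilizer.

{\it Step 1: $S$ is small.} By Lemmas \ref{lem,elementary}(3) and
\ref{lem,trace}, the stabilizers $F$ of the squares in $\mathcal C$ have the
same type, and they are joined by sequences of inclusions. None is elliptic in
$R$. Let $\partial F$ be the set of ends of $R$ with finite $F$-orbit. It is
nonempty because $F$ is small, and it has at most two elements because $F$ is
not elliptic. Its cardinality depends only on the type of $F$, and $F'\le F$
implies $\partial F\subset\partial F'$. So all these sets coincide, and a
subgroup of finite index in $S$ fixes an end of $R$. Every finitely generated
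subgroup of its commutator subgroup fixes an edge of $R$, and so is small. Hence
$S$ is small.

Let $U_0$ be the union of the edges $e$ occurring in $\mathcal C$. It is a
connected union of traces and $S$ acts on it cocompactly, so it is an elementary
$S$-tree. Any element of $G$ sending an edge of $U_0$ into $U_0$ lies in $S$.

{\it Step 2: $G_v\le S$ for each vertex $v$ of $U_0$.} By Lemma
\ref{lem,elementary}(1) there is an edge $e$ of $U_0$ at $v$ such that $G_e$ has
index at most two in $S_v$. So $S_v\in\A$ and $\Min_T(S_v)=T_e$. If $e'$ is an
edge at $v$ and $T_{e'}$ shares an edge with $T_e$, then $e'$ lies in $U_0$.
Applying this also to $e'=ge$, we see that $P=S_v$ satisfies the hypotheses of
Lemma \ref{lem,vertex}(2).

{\it Step 3: $U_0$ is the whole block.} Keep $v$ and $e$ as in Step 2. Let $d$
be an edge at $v$ such that $G_d$ is hyperbolic in some splitting $T'$. Then
$G_e$ is hyperbolic in $T'$, and so is the stabilizer of each edge and vertex of
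$U_0$. Fix an edge $z$ of $T'_d$. Suppose that $u$ is a vertex of $U_0$ with
$z\subset\Min_{T'}(G_u)$, for instance $u=v$. By Lemma
\ref{lem,elementary}(2), applied to the action of $S_u^0$ on this minimal
subtree, each side of $u$ in $U_0$ contains an edge $e'$ with
$z\subset T'_{e'}$. Repeating this, we find a line of $U_0$ inside the trace of
$z$ which contains $d$. By Lemma \ref{lem,elementary}(2) again, $d$ is a
translate of an edge of $U_0$. So $G_d$ is hyperbolic in $T$. Then
$T_d\subset\Min_T(G_v)=T_e$, and $d$ lies in $U_0$.

Thus $S$ is the stabilizer of the block.
\end{proof}

For each edge $e$ in a hanging block choose, $G$-equivariantly, a tree $A_e=T_e$
for some splitting $T$ in which $G_e$ is hyperbolic. It is an admissible
elementary $G_e$-tree with rigid stabilizers. By the \emph{type} of $e$ we mean
the type of the edge stabilizers of $A_e$. By Lemma \ref{lem,compare} it does
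not depend on $T$.

\section{Dealing with further splittings}

In this section $v$ is a vertex of a hanging block and $H=G_v$. The edges of the
block at $v$ are called \emph{cuffs}. One should think of $H$ as the group of a
piece of surface bounded by the cuffs. Another splitting meets this piece in
arcs. Each arc has two ends, and its group is contained in the group found at
one of them.

\subsection{Frames}
The following notion, modelled on Whitehead graphs, records the boundary of a
piece after some arcs have been cut.

\begin{defn}[Frame]
A \emph{frame} $W$ for a subgroup $K\le H$ consists of a $K$-invariant set of
cuffs whose stabilizers lie in $K$, together with a $K$-graph. The vertices of
the graph are called \emph{marks} and its edges \emph{strips}. We require:
\begin{enumerate}
\item the stabilizer of each mark is rigid and lies in $\A$;
\item the half-edges at each mark $m$ are divided equivariantly into two
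nonempty \emph{sides}, and the subgroup $K_m^0\le K_m$ preserving each side is
transitive on each side;
\item $K_m^0\approx K_\eta$ whenever the strip $\eta$ ends at $m$.
\end{enumerate}
The \emph{type} of a strip $\eta$ is the type of $K_\eta$.
\end{defn}

A \emph{placement} of $W$ in an admissible $K$-tree $R$ is an equivariant map
which sends marks to vertices, strips to edge paths, and each cuff $e$ with
$R_e=\emptyset$ to a vertex. The \emph{strands} of an edge $r$ of $R$ are the
passages of strips through $r$, and the cuffs $e$ of $W$ with $r\subset R_e$. A
strand has the type of its strip or cuff. The \emph{anchor groups} of a strand
on a strip $[m,m']$ are $K_m^0$ and $K_{m'}^0$, and the anchor group of a cuff
$e$ is $G_e$.

Let $n(r)$ be the number of $K_r$-orbits of strands of $r$. The \emph{weight} of
$r$ is $0$ if $n(r)=0$, and otherwise it is
$$n(r)\cdot\min_N\,[K_r:K_r\cap N],$$
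where $N$ runs over the anchor groups of the strands of $r$. An anchor group
attaining the minimum \emph{realizes} the weight. A placement is
\emph{quadratic} if every edge has weight $0$ or $2$, and all strands of any one
edge have the same type. In that case, if $N$ realizes the weight of $r$, then
$K_r\cap N$ has this type too whenever $K_r$ is rigid; we call it the type of
$r$.

Two passages on one strip lie in different orbits. So if $n(r)\le2$, tightening
the paths to geodesics either leaves the strands of $r$ unchanged or, when
$n(r)=2$, removes them all. We may therefore tighten whenever it is convenient.

\begin{defn}[Taut frame]
A frame for $K$ is \emph{taut} if the following hold.
\begin{enumerate}
\item[(T0)] If an edge $r$ has weight $0$ for a placement in an admissible
$K$-tree, then $K$ becomes elliptic when all edges outside $Kr$ are collapsed.
\item[(T1)] No placement in an admissible $K$-tree has an edge of weight $1$.
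\item[(T2)] The frame has a quadratic placement in every splitting of $G$.
\end{enumerate}
\end{defn}

In (T2), an edge of weight $2$ has rigid stabilizer in $K$. Indeed a subgroup of
index at most two fixes a mark, or is the stabilizer of a square over a cuff.

\begin{lem}[The initial frame]\label{lem,initial}
The frame for $H$ consisting of all cuffs and no marks is taut.
\end{lem}

\begin{proof}
The edges at $v$ other than cuffs have rigid stabilizers, so (T0) follows from
Lemma \ref{lem,vertex}(1).

An edge of weight $1$ in a tree $R$ lies in $R_e$ for exactly one edge $e$ at
$v$. By Lemma \ref{lem,vertex}(3), $G_e$ contains a $G$-conjugate of itself
which is elliptic in $R$. This conjugate is hyperbolic in $A_e$, since $A_e$
lies in a $G$-tree. This contradicts Lemma \ref{lem,compare} and proves (T1).

The strands of an edge $z$ of a splitting are the edges at $v$ of a trace of
$z$. So (T2) follows from Lemmas \ref{lem,trace} and \ref{lem,elementary}.
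\end{proof}

\subsection{Cutting a frame}\label{ss,cut}
Let $W$ be a taut frame for $K$, where $K$ is generated by finitely many
elements and finitely many rigid subgroups. Let $Y$ be an admissible $K$-tree
with one orbit of edges and with rigid edge stabilizers. Let $f$ be a quadratic
placement of $W$ in $Y$, by geodesics, for which the edges have weight $2$. We
construct a frame $W_w$ for the stabilizer $K_w$ of each vertex $w$ of $Y$.

Fix an edge $y$, and a strand of $y$ with an anchor group $N$ realizing the
weight. Put $K_y^0=K_y\cap N$. We call $y$ \emph{ordinary} if $n(y)=2$, so that
$K_y^0=K_y$, and \emph{reflected} if $n(y)=1$, so that $K_y^0$ has index two.
All constructions below are extended $K$-equivariantly.

\medskip\noindent{\it Folding.}
Replace each cuff $e$ with $Y_e\ne\emptyset$ by a copy of $Y_e$, whose vertices
and edges become marks and strips.

If the chosen strand lies on a strip $\eta=[m,m']$, with $N=K_m^0$, we make one
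more change. Let $P$ be the initial segment of $f(\eta)$ from $f(m)$ up to and
including $y$. Attach a copy of the subtree $NP\subset Y$ to $m$ by its root
$f(m)$, which we put at the top. Replace $\eta$ by a \emph{remainder} strip from
the last vertex of the copy of $P$ to $m'$.

We obtain a frame $W^+$. The copies of $NP$ and of the ascending trees $Y_e$ are
called \emph{combs}. The \emph{group} of a comb is the corresponding conjugate
of $K_m^0$, or $G_e$. The placement $f$ extends to $W^+$ and embeds each comb in
$Y$. For a vertex $u$ of a comb with group $N'$ we have
\begin{equation}\label{eq,comb}
K_u^0=N'\cap K_{f(u)},
\end{equation}
and $K_u=K_u^0$ unless $u$ is a root. Folding does not change the number of
orbits of strands of $y$, or their type. Each strip of $W^+$ goes to a vertex or
to a single edge; in the second case we call it \emph{crossing}.

If $y$ is ordinary, the chosen strand gives a crossing strip over $y$ with
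stabilizer $K_y$, the \emph{top} of $y$. The other crossing strips over $y$ are
its \emph{legs}. If $y$ is reflected, there are exactly two crossing strips over
$y$, each with stabilizer $K_y^0$, and we call both \emph{legs}. In either case
$K_y$ is transitive on the legs.

\medskip\noindent{\it Surgery.}
We give $y$ two marks called \emph{hubs}, one over each endpoint. If $y$ is
ordinary they are the endpoints of its top. If $y$ is reflected they are new
marks with stabilizer $K_y$. For each leg of $y$ and each endpoint $b$ of that
leg, add a new strip from the hub over $f(b)$ to $b$. Then delete all crossing
strips.

Let $W_w$ consist of the marks, strips and remaining cuffs lying over $w$. At an
endpoint of a leg one half-edge has replaced another. At an endpoint of a top, a
$K_y$-orbit of half-edges has replaced a half-edge with stabilizer $K_y$. A new
mark has two half-edges, each with stabilizer $K_y^0$. All new strips have the
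type of $y$. So $W_w$ is a frame for $K_w$, and $K_y^0\le K_u^0$ for each hub
$u$ of $y$.

Join the two hubs of each edge $y$ by a copy of $y$. There is a map $\rho$ from
$W^+$ to the resulting graph. It sends a top to $y$, and it sends a leg to the
path made of its two new strips with $y$ between them. It traverses each strip
of each $W_w$ exactly once.

\begin{prop}[Cutting preserves tautness]\label{prop,cut}
Each frame $W_w$ is taut.
\end{prop}

\subsection{Proof of (T0) and (T1)}
Let $g$ be a placement of $W_w$ in an admissible $K_w$-tree $R$, with an edge
$r$ of weight $0$ or $1$. Collapsing, we may assume that $R$ has one orbit of
edges. Substitute $R$ for $w$ in $Y$, attaching each edge $y$ at the image of
its hub. Then collapse the edges coming from $Y$. We get an admissible $K$-tree
$\hat R\supset R$. Composing with $\rho$ gives a placement of $W^+$ in $\hat R$,
for which $r$ has the same number of orbits of strands as in $R$.

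If the weight is $0$, all strips of $W^+$ go to points. So all cuffs of $W$ have
elliptic stabilizers, and we get a placement of $W$ without strands. By (T0) for
$W$ the group $K$ is elliptic in $\hat R$, and so $K_w$ is elliptic in $R$.

Suppose that the weight is $1$. We first find a placement of $W^+$ with an edge
of weight $1$. The placement in $\hat R$ will do, unless the strand of $r$ lies
on a new strip $[u,b]$ and the weight is realized only at the hub $u$. Then $u$
belongs to an ordinary edge $y$, since for a reflected edge $K_u^0\le K_b^0$.
The strip maps onto the single edge $r$, and $K_r\le K_u^0$. Subdivide $r$, and
fold together the $K_u^0$-translates of its half at $g(u)$, equivariantly. They
become an edge $r'$ with stabilizer $K_u^0\in\A$. Substitute this folded tree
for $w$, but attach $y$ at the endpoint of $r'$ other than $g(u)$. Now the legs
of $y$ avoid the orbit of $r'$, while the top passes through it once. The top
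ends at $u$, so $r'$ has weight $1$.

So let $r$ be an edge of weight $1$ for a placement of $W^+$ in an admissible
$K$-tree, and collapse the other orbits of edges. If the strand of $r$ does not
lie in a copy of some $Y_e$, it comes from a strand of $W$. By \eqref{eq,comb}
that strand has an anchor group containing $K_r$. Then $r$ has weight $1$ for
$W$, which is impossible.

Suppose that the strand lies in $Y_e$. Then $K_r\le K_a^0\le G_e$ for a vertex
$a$ of $Y_e$, and all strands of $r$ lie in $Y_e$. Consider the axis in $Y_e$ of
a hyperbolic element, and two consecutive strips on it among those which do not
go to points. An element of $G_e$ carrying one to the other is hyperbolic in
$Y_e$ or reflects it, so it lies in no conjugate of $K_a^0$ in $G_e$. Hence the
two strips have different images. So the axis maps onto a line, and $e$ is a
strand of $r$ for $W$. It is the only one, and again $r$ has weight $1$ for $W$.
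This contradiction proves (T1). \qed

\subsection{Proof of (T2)}
Let $T$ be a splitting. If $K$ is elliptic in $T$, a constant placement will do.
Otherwise $K$ is hyperbolic. Take a quadratic placement $h$ of $W$ in $T$, by
geodesics, and project it to $\Min_T(K)$. By (T0) every edge of $\Min_T(K)$ has
weight $2$. All paths below stay in this subtree.

\medskip\noindent{\it Step 1: a point on each strip.}
We claim that on the image of each strip $\eta=[m,m']$ of $W$ there is a vertex
$c(\eta)$ with the following property. If the weight of an edge $z$ of $h(\eta)$
is realized at $m$ or at $m'$, then it is realized at the endpoint lying on the
same side of $c(\eta)$ as $z$.

Suppose that $z'$ precedes $z$ on the way from $h(m)$ to $h(m')$, that the
weight of $z$ is realized at $m$, and that the weight of $z'$ is realized at
$m'$. The groups $C=K_z\cap K_m^0$ and $C'=K_{z'}\cap K_{m'}^0$ fix both edges.
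If $C'\le C$, the weight of $z'$ is also realized at $m$. If $C\le C'$, the
weight of $z$ is also realized at $m'$. Otherwise $C$ and $C'$ have index two in
$K_z=CC'=K_{z'}$, and both conclusions hold. So we can take for $c(\eta)$ the
far endpoint of the last edge whose weight is realized at $m$ but not at $m'$,
or $h(m)$ if there is no such edge. We choose these points equivariantly.

\medskip\noindent{\it Step 2: placing $W^+$.}
On a copy of $Y_e$, let $h$ be constant if $T_e=\emptyset$, and otherwise let it
be the map $\lambda:Y_e\to T_e$ of Lemma \ref{lem,compare}. If $\eta=[m,m']$ is
the folded strip, send each vertex $u\ne m$ of the copy of $P$ to the point of
$[h(m),c(\eta)]$ farthest from $h(m)$ which is fixed by $K_u$. The groups $K_u$
decrease along $P$, so this just subdivides the geodesic $h(\eta)$. Each edge of
$T$ keeps its number of orbits of strands, and their type.

For each crossing strip $\beta$ choose equivariantly a vertex $p(\beta)$ on
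$h(\beta)$ as follows. If $\beta$ lies in a comb, take the image of its lower
endpoint. If it lies in a line $Y_e$, take the image of either endpoint. If it
is a strip $\eta$ of $W$, or the remainder of $\eta$, take $c(\eta)$.

The \emph{position} of a strand on a crossing strip $\beta$ is the vertex $f(b)$
of $Y$, where $b$ is the endpoint of $\beta$ on the same side of $p(\beta)$ as
the strand. The position of any other strand is the image under $f$ of its strip
or cuff.

\medskip\noindent{\it Step 3: placing $W_w$.}
If $y$ is ordinary, let $q(y)$ be the point $p$ of its top. If $y$ is reflected,
let $q(y)$ be the midpoint between the points $p$ of its two legs, and send both
hubs there. In both cases $q(y)$ is a vertex fixed by $K_y$. Let $T^y$ be the
union of the segments $[q(y),p(\beta)]$ over the legs $\beta$ of $y$. Send the
new strip from a hub $u$ to an endpoint $b$ of a leg $\beta$ to the path
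$$[h(u),q(y)]\cdot[q(y),p(\beta)]\cdot[p(\beta),h(b)].$$
This places each $W_w$ in $T$. We show that the placement is quadratic.

Fix an edge $z$ of $\Min_T(K)$. Its strands in $W_w$ are of two kinds.
\begin{enumerate}
\item[(i)] There are those coming from strands in $W^+$ with position $w$. A
passage on the top of $y$ is repeated once for each leg, but then $K_y$ fixes
$z$ and is transitive on the copies.
\item[(ii)] For each edge $y$ at $w$ with $z\subset T^y$, there are the passages
on the segments $[q(y),p(\beta)]$. They form one orbit of $K_y\cap K_z$, because
$K_y$ fixes $q(y)$ and is transitive on the legs.
\end{enumerate}
In case (ii), if $u$ is the hub of $y$ over $w$, then
\begin{equation}\label{eq,hub}
K_y\cap K_z\le K_y^0\le K_u^0 .
\end{equation}
Indeed, for reflected $y$ the other elements of $K_y$ exchange the two halves of
the segment $T^y$.

\medskip\noindent{\it Step 4: the anchor of $z$.}
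Choose a strand of $z$ in $W$ with an anchor group $N'$ realizing the weight. If
it lies on a strip $\eta$, take $N'=K_m^0$, where $m$ is the endpoint on the
same side of $c(\eta)$ as $z$. Put $C=K_z\cap N'$. Let $s$ be a corresponding
strand in $W^+$, and let $w_0$ be its position. We claim that there is a vertex
$o$ of $Y$, fixed by $C$, such that:
\begin{enumerate}
\item[(a)] $C\cap K_{w_0}$ lies in an anchor group of a strand of $z$ in
$W_{w_0}$;
\item[(b)] if $y$ is an edge of $[o,w_0]$ with $z\subset T^y$, and $w$ is its
endpoint nearer to $o$, then $K_y\cap K_z\le C$, and $C\cap K_w\le K_u^0$ for
the hub $u$ of $y$ over $w$.
\end{enumerate}

We can take $o=w_0$ if the side of $m$ containing $\eta$ has not been folded, or
if the strand is a cuff $e$ with $Y_e=\emptyset$. We can also do so if the
strand is a cuff $e$ and $Y_e$ is a line, since $C$ then acts trivially on $Y_e$
by Lemma \ref{lem,compare}.

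In the remaining cases $N'$ is the group of a comb. The strand $s$ lies on a
strip descending from the vertex of this comb over $w_0$, so (a) follows from
\eqref{eq,comb}. If the comb has a root, let $o$ be its image. If the comb is
$Y_e$, the rigid group $C$ fixes an upward ray in it, and we let $o$ be a vertex
of this ray above $w_0$.

Let $y$ be as in (b). Let $\beta$ be the strip of the comb over $y$ and let $a$
be its lower endpoint, so that $p(\beta)=h(a)$. By Step 2, $h(a)$ is the lowest
point fixed by $K_a$ on a geodesic which continues downwards through $z$. So
$K_a$ moves the edge leaving $p(\beta)$ in the direction of $z$. On the other
hand $K_a\le K_y$ fixes $q(y)$. Hence $p(\beta)$ lies between $q(y)$ and $z$. If
$\beta$ were a leg, $T^y$ would lie in the ball of radius $d(q(y),p(\beta))$
about $q(y)$, and would not contain $z$. So $\beta$ is the top of $y$. Then
$K_y\le N'$, the hubs of $y$ lie in the comb, and (b) follows from
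\eqref{eq,comb}.

\medskip\noindent{\it Step 5: counting strands.}
The orbit $K_zo$ has one or two points. Let $o'$ be its midpoint, a vertex fixed
by $K_z$. Let $\Phi\subset Y$ be the forest consisting of all vertices and of
the edges $y$ with $z\subset T^y$. Then $\Phi/K_z$ is a subforest of the tree
$Y/K_z$. It has finitely many edges, since $T^y/K_y$ is finite. For each of the
$n(z)$ orbits of strands of $z$ in $W^+$, attach an extra edge, a \emph{tail},
to $\Phi/K_z$ at its position. By Step 3, the valence of the image of $w$ is now
the number of orbits of strands of $z$ in $W_w$.

Root each component at its vertex nearest to $o'$. If $w$ is not a root, then
$K_z\cap K_w$ fixes the edge of $\Phi$ leading from $w$ towards $o'$. By
\eqref{eq,hub}, it lies in an anchor group of a strand of $z$ in $W_w$. So the
weight of $z$ for $W_w$ equals the valence, and by (T1) for $W_w$ this is at
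least $2$. It follows that every branch leaving a root ends in a tail. In
particular, a component without tails is a single vertex, at which $z$ has
weight $0$.

Let $w_*$ be the root of the component of $\Phi$ containing $w_0$. Then
$C\cap K_{w_*}$ lies in an anchor group of a strand of $z$ in $W_{w_*}$. If
$w_*=w_0$ this is (a). Otherwise let $y$ be the first edge of $[w_*,w_0]$. If
$y\subset[o',o]$, then $C$ fixes $y$ and we use \eqref{eq,hub}. If not, then
$y\subset[o,w_0]$ with $w_*$ nearer to $o$, and we use (b).

Suppose that $n(z)=2$. Then $C=K_z$, so by (T1) the root has valence at least
$2$. There are only two tails. So the component is an arc ending in the two
tails, and $z$ has weight $2$ at each of its vertices.

Suppose that $n(z)=1$. Then the component is an arc from the root to the tail,
and $z$ has weight $2$ at its vertices other than the root. At the root the
valence is $1$ and $C\cap K_{w_*}$ has index at most two in $K_z\cap K_{w_*}$.
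So the weight there is at most $2$, and it equals $2$ by (T1).

\medskip\noindent{\it Step 6: types.}
Strands of kind (i) have the type of $z$, and strands of kind (ii) have the type
of $y$. It remains to show that these agree when $y$ is an edge of $\Phi$.

By Step 5, $y$ lies between $o'$ and the position of a strand of $z$ in $W^+$.
The stabilizer of that strand in $K_z$ therefore lies in
$K_y\cap K_z\le K_y^0$, and so $C\preceq K_y^0$.

Conversely, the stabilizer of a leg $\beta$ with $z\subset[q(y),p(\beta)]$ lies
in $K_y\cap K_z$. So it suffices to show that $K_y\cap K_z\le C$. This is clear
if $n(z)=2$. If $n(z)=1$ we may translate by $K_z$ and assume that
$y\subset[o',w_0]$. If $y\subset[o,w_0]$ we use (b). Otherwise $y\subset[o',o]$,
and no element of $K_z\setminus C$ fixes an edge of this segment. This completes
the proof of Proposition \ref{prop,cut}. \qed

\subsection{Passing to the limit}
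Let $\Lambda$ be the disjoint union of the trees $A_e$ over all cuffs. The group
$H$ acts on it, and $\Lambda/H$ is a finite union of circles and segments.

\begin{prop}[Vertex space]\label{prop,vertexspace}
There are a cocompact $H$-tree $S_v$ and an equivariant map $\Lambda\to S_v$,
sending vertices to vertices and edges to geodesics, such that:
\begin{enumerate}
\item the vertex stabilizers of $S_v$ are rigid, and its edge stabilizers lie in
$\A$;
\item $G_d$ is elliptic in $S_v$ for each edge $d$ at $v$ which is not a cuff;
\item $\Lambda/H$ traverses each edge of $S_v/H$ once or twice;
\item if an edge $\eta$ of $\Lambda$ traverses an edge $s$, then $H_\eta$ lies
in a subgroup $H_s^0\le H_s$ of index at most two with $H_s^0\approx H_\eta$,
and $H_s^0=H_s$ if the image of $s$ is traversed twice.
\end{enumerate}
\end{prop}

\begin{proof}
We construct cocompact admissible $H$-trees $Y_k$ with rigid edge stabilizers,
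each refining the previous one. The vertex stabilizers carry taut frames,
equivariantly, and each end of each edge is attached to a mark. Let $\Omega_k$
be the graph formed by these frames and the edges of $Y_k$, each remaining cuff
$e$ being represented by $A_e$. We also construct equivariant maps
$\Lambda\to\Omega_k$. Modulo $H$, they traverse each strip exactly once, by an
edge whose stabilizer has the type of the strip, and they satisfy (3) and (4)
for the edges of $Y_k$.

Start with a point $Y_0$ and the frame of Lemma \ref{lem,initial}. Enumerate the
splittings of finite type as $T_1,T_2,\dots$. Given $Y_k$, let $T$ be the first
of them which it does not dominate; if there is none, put $Y_{k+1}=Y_k$. Let $K$
be a vertex stabilizer of $Y_k$ which is not elliptic in $T$. Since $H$ is
finitely generated, $K$ is generated by finitely many elements and finitely many
incident edge groups. So it is hyperbolic in $T$, and $\Min_T(K)/K$ is finite.

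Let $Y$ be obtained from $\Min_T(K)$ by collapsing all orbits of edges but one.
By (T2) and (T0), it satisfies the hypotheses of subsection \ref{ss,cut}.
Substitute $Y$ for the vertex, attaching the old edges at the images of their
marks. This gives $Y_{k+1}$, and Proposition \ref{prop,cut} gives its taut
frames. Map $\Omega_k$ to $\Omega_{k+1}$ by folding, using
$\lambda:A_e\to Y_e$ on the cuffs which are replaced, and then applying $\rho$.
Modulo $H$, a new edge $y$ is traversed twice if it is ordinary and once if it
is reflected, and (4) holds with the subgroup $K_y^0$.

Each such step lowers the total number of edges of the graphs $\Min_T(K)/K$,
summed over the orbits of vertices. So every $T_j$ is dominated by $Y_k$ for
large $k$.

Let $P_1,\dots,P_n$ be the stabilizers of representatives of the $H$-orbits of
edges at $v$. Since $G$ is finitely presented and $U$ has finite type, $H$ is
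finitely presented relative to the $P_i$ \cite[Section 4]{GL}. This means that
it is the quotient of $P_1*\dots*P_n*\mathbb F$ by finitely many relations,
where $\mathbb F$ is free of finite rank. Take a tree for this free product with
trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates
of the $P_i$. Substitute $A_e$ for the vertex of each $P_i=G_e$ with $e$ a cuff.
Divide by the kernel of the map to $H$, which acts freely, and cone off finitely
many free orbits of loops representing the relations. We get a simply connected
cocompact $H$-complex $M\supset\Lambda$, made of triangles, with rigid vertex
stabilizers. The groups in (2) fix vertices of $M$.

The vertices of $\Lambda$ have compatible images in the trees $Y_k$. As these
trees are admissible, we can choose compatible images for the other vertices of
$M$. Let $S$ be the tree given by Lemma \ref{lem,tracks}. It dominates the
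restriction to $H$ of every $T_j$, so its vertex stabilizers are rigid. Its edge
stabilizers fix edges of some $Y_k$, and the passages of $\Lambda$ through an
edge of $S$ are among its passages through the image of that edge in $Y_k$. So
(1), (2) and (4) hold, and each edge of $S/H$ is traversed at most twice.

The group $H$ is not rigid, so it is hyperbolic in $S$. Let $S_v=\Min_S(H)$ and
project $\Lambda$ to it. If an orbit of edges of $S_v$ were not traversed,
collapsing the other orbits would contradict Lemma \ref{lem,vertex}(1). This
proves (3).
\end{proof}

\section{JSJ-decomposition}

\begin{defn}[Enclosing group]\label{defn,enclosing}
A subgroup $E\le G$ is \emph{enclosing} if it acts on a contractible polygonal
2-complex $X$, each cell being fixed pointwise by its stabilizer, such that:
\begin{enumerate}
\item $\Sigma=X/E$ is a compact connected surface, possibly with boundary;
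\item vertex stabilizers are rigid, and edge and face stabilizers lie in $\A$;
\item there is a group $F$, the \emph{fiber}, such that the stabilizers of the
faces, and of the edges not over $\partial\Sigma$, have the type of $F$. The
stabilizer of an edge over $\partial\Sigma$ has a subgroup of index at most two
which has the type of $F$ and contains the adjacent face stabilizers.
\end{enumerate}
\end{defn}

Thus $E$ is the fundamental group of a developable complex of groups over
$\Sigma$ \cite[III.$\mathcal C$]{BH}.

Let $Q$ be the stabilizer of a hanging block. Choose the trees $S_v$ of
Proposition \ref{prop,vertexspace} equivariantly. For each edge $e=[v,v']$ of
the block, glue $A_e\times[0,1]$ to $S_v$ and $S_{v'}$ by the maps given there.
Call the resulting complex $X_Q$. Its faces are the products of the edges of the
$A_e$ with $[0,1]$.

\begin{prop}[The complex of a block]\label{prop,block}
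The complex $X_Q$ is contractible, and $Q$ acts on it cocompactly with rigid
vertex stabilizers. Let $X$ be the closure of a component of the complement of
the vertices. Then the action on $X$ makes its stabilizer an enclosing group.
The incidence graph between these subcomplexes and the vertices of $X_Q$ is a
tree.
\end{prop}

\begin{proof}
The complex is a tree of spaces whose vertex and edge spaces are trees, so it is
contractible. The statements about cocompactness and vertices follow from
Proposition \ref{prop,vertexspace}.

Each edge lies in one or two orbits of faces under its stabilizer. For the edges
of $S_v$ this is Proposition \ref{prop,vertexspace}(3), and for the edges
$\{a\}\times[0,1]$ it is Lemma \ref{lem,elementary}(1). So $X_Q/Q$ is obtained
from finitely many polygons by gluing some sides in pairs and identifying some
vertices.

Form the graph whose vertices are the subcomplexes $X$ and the vertices of
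$X_Q$, with one edge for each component of the link of each vertex. The group
$\pi_1(X_Q)$ maps onto its fundamental group, so it is a tree. Hence each $X$ is
a retract of $X_Q$ and has connected links. So $X$ is contractible, and its
quotient by its stabilizer is a connected surface. Any two faces of $X$ are
joined by a sequence of faces sharing edges. So condition (3) of Definition
\ref{defn,enclosing} follows from Proposition \ref{prop,vertexspace}(4) and
Lemma \ref{lem,elementary}.
\end{proof}

\begin{lem}[Splittings come from curves]\label{lem,curves}
For every splitting $T$ there is a finite system of disjoint simple closed
curves and properly embedded arcs in $X_Q/Q$, avoiding the vertices, whose dual
$Q$-tree maps to $T$ equivariantly, sending edges to edges. The same holds for
any enclosing group.
\end{lem}

\begin{proof}
Since the vertex stabilizers are rigid, we can map the 1-skeleton equivariantly
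to $T$, sending edges to geodesics. The boundary of a face goes to a closed path
in a tree, so its passages through midpoints of edges cancel in unlinked pairs.
Join these pairs by disjoint arcs in the face, equivariantly. The arcs fit
together into two-sided tracks, whose dual tree maps to $T$. Their image in the
quotient is a compact properly embedded 1-manifold.
\end{proof}

Let $J$ be the splitting obtained from $U$ by collapsing each block to a point.
Its edge stabilizers are rigid. By Lemma \ref{lem,vertex}(1), a vertex of $U$
lying in no block has rigid stabilizer. So by Proposition \ref{prop,fiber}, each
vertex stabilizer of $J$ is rigid, or small, or the stabilizer of a hanging
block.

\begin{thm}[JSJ-decomposition over small groups]\label{thm,jsj}
Every finitely presented group $G$ has a finite graph of groups decomposition
$\Gamma$ with the following properties.
\begin{enumerate}
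\item All edge groups are rigid.
\item Each vertex group is rigid, small, or enclosing. In the last case each
adjacent edge group fixes a vertex of the complex $X$.
\item Every splitting $T$ is dominated by a refinement of $\Gamma$ whose new
edge groups lie in $\A$. It is obtained by splitting the small vertex groups,
and by cutting each surface along finitely many disjoint simple closed curves
and arcs.
\item If $T$ is given in advance, then $\Gamma$ and the curves for $T$ can be
chosen so that each curve lifts to trees in $X$. The group of the curve is then
an ascending HNN extension of a face group, or an extension of $D_\infty$ by a
face group.
\end{enumerate}
\end{thm}

\begin{proof}
For each vertex of $J$ coming from a hanging block, substitute the incidence
tree of Proposition \ref{prop,block}. By Proposition
\ref{prop,vertexspace}(2) we can attach the edges of $J$ at vertices of $X_Q$.
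Each new edge group fixes a vertex of $X_Q$. So the quotient $\Gamma$ satisfies
(1) and (2).

For (3), substitute for each enclosing vertex the tree of Lemma
\ref{lem,curves}, in which the adjacent edge groups are elliptic. The other
vertex groups which are not elliptic in $T$ are small and finitely generated.
Substitute for them their minimal subtrees in $T$.

For (4), use Proposition \ref{prop,maximal} to choose $U$ dominating $T$, and
take the images of the trees $A_e\times\{\frac12\}$ as the curves. The
stabilizer of each complementary region fixes a vertex of $U$, and so is
elliptic in $T$. The group of the curve is $G_e$, and its action on the
elementary tree $A_e$ gives it the stated form.
\end{proof}

Following \cite{GL}, a \emph{JSJ-decomposition over $\A$} is a splitting with
rigid edge stabilizers which dominates every other such splitting. A vertex
group is \emph{flexible} if it is not rigid.

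\begin{thm}[Flexible vertices]\label{thm,flexible}
Let $Q$ be a flexible vertex group of a JSJ-decomposition over $\A$ of a
finitely presented group $G$. Then either $Q$ is small, or $Q$ acts cocompactly
on a contractible 2-complex with rigid vertex stabilizers which is a union of
complexes of enclosing groups, meeting only at vertices. In the second case the
quotient is a compact surface with finitely many points identified, and the
restriction to $Q$ of any splitting is dominated by the tree dual to a finite
system of disjoint simple closed curves and arcs on this surface.
\end{thm}

\begin{proof}
We show that $J$ is a JSJ-decomposition. Let $T$ be a splitting with rigid edge
stabilizers. It has a refinement dominating $U$, so by maximality there is an
equivariant map $U\to T$, which we take to be geodesic on edges. An edge whose
stabilizer is not rigid must go to a point. So $J$ dominates $T$.

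Any two JSJ-decompositions dominate each other, and a flexible vertex group
fixes no edge in either. So they have the same flexible vertex groups, and $Q$
is the stabilizer of a block. The theorem now follows from Propositions
\ref{prop,fiber} and \ref{prop,block} and Lemma \ref{lem,curves}.
\end{proof}

\section{Final remarks}

Suppose that the fiber $F$ of an enclosing group $E$ is not conjugate in $G$ to
a proper subgroup of itself. Then nested groups of its type are equal. So all
faces of $X$ have the same stabilizer, which we may take to be $F$, and each
edge lies in at most two faces. Removing open neighbourhoods of the vertices
with infinite link leaves a simply connected surface on which $E/F$ acts
properly and cocompactly. Thus $E$ is an extension of a 2-orbifold group by $F$.

The same conclusion holds when all groups in $\A$ are slender. Their elementary
trees are lines, so in sections 5 and 6 one can read $\preceq$ as inclusion and
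$\approx$ as equality. In this way one gets back enclosing groups of the form
found in \cite{FP}.

In general we have shown that the face groups and interior edge groups of a
surface embed in one another. They are therefore isomorphic if, for instance,
one of them is finitely generated abelian, as for the cyclic fiber in the
Baumslag-Solitar example of \cite[Section 6]{FP}. We do not know whether they
can always be chosen isomorphic, as a literal reading of \cite{AIM} would
require. The index two over the boundary occurs already for reflection
orbifolds. We also do not know whether one cell structure on the surfaces can
satisfy Theorem \ref{thm,jsj}(4) for all splittings at once.

\end{document}
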